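\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}^{+}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}

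\begin{document}

\title[Monotone random walks are Markov shifts]{Recurrent monotone random walks and conservative inner functions are Markov shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-sided shift of every recurrent monotone random walk is isomorphic to a countable state Markov shift, with a renewal sequence read off from one orbit of the reciprocal Cauchy transform. In particular, the natural extension of every conservative parabolic inner function is a Markov shift. No assumption is made on moments, boundary regularity or entropy. We then show that a monotone random walk is a factor of the lazy simple random walk if and only if its step law has mean zero and finite variance. Such walks are classified up to isomorphism by one explicit number in $[2\pi,\infty]$. The value $2\pi$ belongs to Boole's transformation and the value $\infty$ to the classical random walk.
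\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an analytic self-map of the upper half-plane $\CP$ such that $F(iy)\sim iy$ as $y\to\infty$. Then $F$ is the reciprocal Cauchy transform of a probability measure $\mu$ on $\RR$, and its iterates $F^{\circ n}$ correspond to the monotone convolution powers $\mu^{\triangleright n}$. These powers are the one-dimensional laws of a classical Markov chain, the \emph{monotone random walk} \cite{Biane,LM}, for which Lebesgue measure is invariant. If $\mu$ is singular, then $F$ is inner and the walk follows the backward orbits of the boundary map $T$ of $F$. Our goal is to identify these infinite measure preserving systems up to isomorphism.

Wang \cite{Wang} proved that $\mu$ obeys the monotone central limit theorem exactly when it obeys the classical one, and he deduced a sufficient condition for the conservativity of $T$. Arizmendi, Salazar and Wang \cite{ASW} showed that the return sequence of $T$ is then regularly varying with index $1/2$, as it is for a classical walk. Recently Aaronson \cite{A26} proved a strong ratio limit theorem for all conservative parabolic inner functions. In each of these results $T$ behaves asymptotically like a Markov chain. We show that there is an isomorphism behind this behavior.

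The first result (Theorem \ref{thm:markov}) says that \emph{every} recurrent monotone random walk is isomorphic to a Markov shift on countably many states, one of which has explicit return probabilities. For an inner function with an interior fixed point, Craizer \cite{Craizer} proved that the natural extension is a Bernoulli shift. Our theorem settles the remaining conservative case, in which the invariant measure is infinite. The methods of piecewise expanding maps do not apply in this generality. An inner function can be discontinuous at every boundary point, and almost every fiber of $T$ can carry a continuous conditional measure (see \cite{AN} for examples in the disc).

The second result is a dynamical form of the monotone central limit theorem. The monotone walk is a factor of the lazy simple random walk on $\mathbb Z$ if and only if $\mu$ has mean zero and finite variance (Theorem \ref{thm:clt}). For these measures the number
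\[
\kappa(\mu)=\frac{1}{\sqrt{\operatorname{var}(\mu)}}\int_{-\infty}^{\infty}\log F'(x)\,dx
\]
is a complete isomorphism invariant, and $\kappa(\mu)=\infty$ means that the monotone walk is isomorphic to the classical one (Theorem \ref{thm:class}). The closest earlier results in infinite measure are the isomorphism theorems for classical random walks due to Aaronson and Keane \cite{AK} and to Aaronson, Liggett and Picco \cite{ALP}. There the Markov structure is given from the start. For parabolic inner functions, return sequences have been used since \cite{A78} to tell boundary maps apart, but we know of no published theorem in the opposite direction.

Let us describe the method. We push a Brownian path forward by the iterates of $F$ and cut its images along a horizontal line. The pieces form a Markov chain which has the walk as a factor. (Brownian paths were used in the ergodic theory of rational maps by Lalley \cite{Lalley}.) This chain regenerates, by Nummelin's splitting \cite{Nummelin}. The difficulty is that the regeneration times depend on randomness which the walk does not contain. To remove it, we introduce a sparse noisy observation of the walk and prove that the whole Brownian system is relatively Bernoulli over it. The necessary estimate is a telescoping sum of imaginary parts, and this is why no regularity is needed. The principle that nondegenerate observations preserve conditional mixing comes from filtering theory \cite{vH}. Finally, Austin's relative weak Pinsker theorem \cite{Austin} supplies independent randomness inside the walk, and Thouvenot's theory \cite{Th} lets us exchange it for the randomness that was added. The comparison of renewal sequences by means of Kaluza sequences is taken from \cite{AK,ALP}.

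Section 2 fixes the notation and lists the results that we quote. The theorems are stated in Section 3 and proved in Section 4.

\section{Setting and Basic Properties}

\subsection{Monotone random walks}

For a probability measure $\mu$ on $\RR$, let $1/F_\mu(z)=\int(z-t)^{-1}d\mu(t)$. Monotone convolution is defined by $F_{\mu\triangleright\nu}=F_\mu\circ F_\nu$. Throughout, $\mu$ is \emph{nondegenerate}, that is, not a point mass, and $F=F_\mu$. We have
\[
F(z)=z+c_0+\int\Big(\frac1{t-z}-\frac{t}{1+t^2}\Big)d\rho(t),
\]
where $c_0\in\RR$, $\rho\neq0$ and $\int(1+t^2)^{-1}d\rho<\infty$. The function $F$ is inner if and only if $\rho$, or equivalently $\mu$, is singular. The variance of $\mu$ is finite if and only if $\rho$ is finite. In that case $\rho(\RR)=\operatorname{var}(\mu)$ and $F(z)=z-m(\mu)+\int(t-z)^{-1}d\rho(t)$, where $m(\mu)$ is the mean. (See \cite[Sections 2 and 3.3]{Wang}.) Since $|t-z|\le2|t+i||z+i|$, there is $c>0$ such that
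\begin{equation}\label{eq:gain}
\Im F(z)-\Im z=\Im z\int\frac{d\rho(t)}{|t-z|^2}\ \ge\ c\,\frac{\Im z}{|z+i|^2},\qquad z\in\CP.
\end{equation}
For real $x$ we write $F(x)$ for the boundary value, which exists almost everywhere, and we put
\[
F'(x)=1+\int\frac{d\rho(t)}{(t-x)^2}\in(1,\infty].
\]

Let $P_z(x)=\pi^{-1}\Im(x-z)^{-1}$ be the Poisson kernel at $z\in\CP$. We use the same symbol for the corresponding measure, and we set $P_z=\delta_z$ for real $z$. Poisson's formula for the bounded functions $1/(F(z)-\bar w)$, $w\in\CP$, gives
\begin{equation}\label{eq:poisson}
\int P_{F(x)}\,P_z(x)\,dx=P_{F(z)}.
\end{equation}
Testing against Poisson kernels in $x$, we obtain
\[
dx\,P_{F(x)}(dx')=dx'\,(\delta_{x'}\triangleright\mu)(dx).
\]
Thus there is a stationary $\sigma$-finite Markov measure on sequences $(x_n)_{n\in\mathbb Z}$ under which $x_0$ has Lebesgue law and $x_{n+1}$ has conditional law $P_{F(x_n)}$. We denote its shift by $\bY_\mu$. Read backwards, the sequence is the monotone random walk, whose transition kernel is $x\mapsto\delta_x\triangleright\mu$. If $\mu$ is singular, then $x_{n+1}=Tx_n$ and $\bY_\mu$ is the natural extension of $T$. A dilation of $\mu$ only multiplies the measure of $\bY_\mu$ by a constant.

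We call $\mu$ \emph{recurrent} if
\begin{equation}\label{eq:rec}
\sum_{n=1}^\infty\Im\frac{-1}{F^{\circ n}(z)}=\infty.
\end{equation}
By Harnack's inequality this does not depend on $z\in\CP$. For singular $\mu$ it is Aaronson's criterion for the conservativity of $T$ \cite{A78}. In general, \eqref{eq:poisson} and the Borel--Cantelli lemma show that $\mu$ is recurrent if $\bY_\mu$ is conservative, and the converse is contained in Theorem \ref{thm:markov}. By \eqref{eq:gain} and Dini's theorem, recurrence implies
\begin{equation}\label{eq:up}
\Im F^{\circ n}\uparrow\infty\quad\text{uniformly on compact subsets of }\CP.
\end{equation}

\subsection{Entropy and Bernoulli extensions}

A \emph{system} is an invertible, conservative, ergodic, measure preserving transformation of a standard $\sigma$-finite measure space $(X,m)$. The symbol $\cong$ denotes a measure preserving isomorphism. ``Up to scale'' means after multiplying one of the measures by a constant. A \emph{factor} is an invariant $\sigma$-algebra $\cA$ on which $m$ is $\sigma$-finite, and $\bA$ is the system that it defines.

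Given factors $\cA$ and $\cB$, induce on a set $A\in\cA$ with $0<m(A)<\infty$. The Krengel entropy $h(\bA)$ is $m(A)$ times the induced entropy of $\cA$. The relative entropy $h(\cB|\cA)$ is $m(A)$ times the induced entropy of $\cA\vee\cB$ relative to $\cA$. Neither depends on $A$ \cite{Krengel,DR}. The following properties are inherited from the induced system.

\begin{enumerate}
\item[(\textbf{P1}).] The quantity $h(\cB|\cA)$ increases with $\cB$ and decreases with $\cA$. Moreover,
\[
h(\cB\vee\cB'|\cA)=h(\cB|\cA)+h(\cB'|\cA\vee\cB),\qquad h(\bA\vee\mathbf B)=h(\bA)+h(\cB|\cA).
\]
\item[(\textbf{P2}).] Put $\eta(p)=-p\log p-(1-p)\log(1-p)$. If the translates of a set $E$ generate $\cB$, and $m$ is $\sigma$-finite on a $\sigma$-algebra $\mathcal D\subset\cA$, then
\[
h(\cB|\cA)\le\int\eta\big(m(E|\mathcal D)\big)\,dm.
\]
(Record the visits to $E$ between two visits to $A$, and use subadditivity of entropy and Kac's formula.)
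\end{enumerate}

Let $\bU$ be the shift of an i.i.d.\ sequence of uniform variables. We say that $\cB\supset\cA$ is \emph{Bernoulli over} $\cA$ if it is isomorphic over $\cA$ to a factor lying between $\bA$ and $\bA\times\bU$. This relation is transitive and passes to intermediate factors. It holds whenever $\cB$ is obtained by adjoining a stationary family of variables, or of blocks, which are conditionally independent given $\cA$.

Inducing $\bA\times\bU$ on $A$ again gives a product with $\bU$, since $[0,1]^k$ and $[0,1]$ are isomorphic. So the relative theory of \cite{Th} applies to the induced systems. We refer to \cite{Kieffer} and \cite[Part II]{Austin} for a base of arbitrary entropy, and to \cite{Mey} for its use in infinite measure.

\begin{enumerate}
\item[(\textbf{P3}).] (Thouvenot) $\cB$ is Bernoulli over $\cA$ if and only if the induced system of $\cB$ is the direct product of that of $\cA$ and a Bernoulli shift, which may be trivial or have infinite entropy. By Ornstein's theorem \cite{Orn}, such an extension is determined by $s=h(\cB|\cA)$, and every $s\in[0,\infty]$ occurs. We denote it by $\bA[s]$. Thus
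\[
\bA[0]=\bA,\qquad\bA[s][t]\cong\bA[s+t],\qquad\bA[\infty]\cong\bA\times\bU.
\]
\item[(\textbf{P4}).] (Thouvenot) An increasing union of Bernoulli extensions of $\cA$ is Bernoulli over $\cA$. A finite-valued process $(Q_j)$ of the induced system generates a Bernoulli extension if it is relatively very weak Bernoulli. This holds, in particular, if the expected total variation distance between the laws of $(Q_j)_{j\ge k}$ given $\cA\vee\sigma(Q_j:j<0)$ and given $\cA$ tends to zero as $k\to\infty$.
\item[(\textbf{P5}).] (Relative Pinsker formula; see \cite[Chapter 18]{Glasner}) For a finite-valued process of the induced system, the relative tails $\bigcap_k(\cA\vee\sigma(Q_j:j\ge k))$ and $\bigcap_k(\cA\vee\sigma(Q_j:j\le-k))$ coincide.
\item[(\textbf{P6}).] (Austin \cite[Theorem A]{Austin}) If $\cA\subset\cB$ and $\delta>0$, there is a factor $\cA'$ between them such that $h(\cA'|\cA)<\delta$ and $\cB$ is Bernoulli over $\cA'$.
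\end{enumerate}

\subsection{Renewal shifts}

Let $a=(a_n)_{n\ge1}$ be positive, and suppose that $1,\eps a_1,\eps a_2,\dots$ is a null recurrent renewal sequence. We write $\bR_\eps(a)$ for the shift of the stationary $\{0,1\}$-valued renewal process, normalized so that a renewal at time $0$ has measure $\eps$.

Every $\bR_\eps(a)[s]$ is a countable state Markov shift. Indeed, attach independent labels from a countable alphabet to the gaps of length at least two, choosing the label entropy so that the relative entropy is $s$. Use one state for the renewal times, and the states (length, label, position) inside the gaps. The resulting chain is irreducible, aperiodic and null recurrent.

Such a shift is rationally ergodic with return sequence $a_1+\dots+a_n$. If one rationally ergodic system is a factor of another, their return sequences are asymptotically equal. Multiplying the measure by a constant divides the return sequence by that constant. For these facts see \cite[Section 3.3 and Chapter 5]{A}.

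\section{Main Results}

\subsection{The Markov property}

Call $y>0$ \emph{admissible} if the set $\{x\in\RR:\Im F^{\circ k}(x)=y\}$ is Lebesgue null for every $k\ge1$. All but countably many $y$ are admissible, and all are admissible if $\mu$ is singular. For an admissible $y$, put
\begin{equation}\label{eq:an}
a_n=\frac1\pi\,\Im\frac{1}{iy-F^{\circ n}(2iy)},\qquad n\ge1.
\end{equation}

\begin{thm}\label{thm:markov}
Let $\mu$ be a nondegenerate recurrent probability measure on $\RR$. For every sufficiently small $\eps>0$ there is $s\in[0,\infty]$ such that
\[
\bY_\mu\cong\bR_\eps(a)[s].
\]
In particular, $\bY_\mu$ is isomorphic to the shift of an irreducible, aperiodic, null recurrent Markov chain on a countable set. This chain has a state of mass $\eps$ whose $n$-step return probability is $\eps a_n$ for every $n\ge1$.
\end{thm}

A non-M\"obius inner function with conservative boundary map either has an interior fixed point or is conjugate to $F_\mu$ for a singular recurrent $\mu$ \cite[Chapter 6]{A}. The first case is covered by \cite{Craizer}, so we obtain the following.

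\begin{cor}
If the boundary map of a non-M\"obius inner function is conservative, then its natural extension is isomorphic to a countable state Markov shift.
\end{cor}

\begin{rem}
Every isomorphism invariant result on Markov shifts now applies to $\bY_\mu$. For instance, a system is $d$-recurrent if each set of positive measure is visited at times $0,n,\dots,dn$, for some $n\ge1$, by a set of points of positive measure. By the theorem of Aaronson and Nakada \cite{ANak} for Markov shifts, $\bY_\mu$ is $d$-recurrent if and only if $\sum_na_n^d=\infty$.
\end{rem}

\subsection{Comparison with the classical random walk}

Let $\bS$ be the two-sided shift of the random walk on $\mathbb Z$ whose steps $-1,0,1$ have probabilities $1/4,1/2,1/4$. We give each site the mass $\sqrt{2\pi}$.

\begin{thm}\label{thm:clt}
For a nondegenerate probability measure $\mu$ on $\RR$, the following are equivalent.
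\begin{enumerate}
\item The measure $\mu$ has mean zero and finite variance.
\item The product $\bY_\mu\times\bU$ is isomorphic to $\bS$, up to scale.
\item The shift $\bY_\mu$ is a factor of $\bS$, up to scale.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:class}
Let $\mu$ and $\nu$ be nondegenerate, with mean zero and finite variance. Then
\begin{equation}\label{eq:entropy}
h(\bY_\mu)=\int_{-\infty}^\infty\log F_\mu'(x)\,dx .
\end{equation}
Put $\kappa(\mu)=h(\bY_\mu)/\sqrt{\operatorname{var}(\mu)}$. Up to scale,
\begin{enumerate}
\item $\bY_\mu$ is isomorphic to $\bY_\nu$ if and only if $\kappa(\mu)=\kappa(\nu)$;
\item $\bY_\mu$ is a factor of $\bY_\nu$ if and only if $\kappa(\mu)\le\kappa(\nu)$;
\item $\bY_\mu$ is isomorphic to $\bS$ if and only if $\kappa(\mu)=\infty$. This is the case whenever $\mu$ is not singular.
\end{enumerate}
\end{thm}

For infinite variance, Theorem \ref{thm:markov} reduces the isomorphism problem to the one for renewal shifts, and we do not solve the latter. Our theorems concern the invertible systems, not the one-sided maps $T$.

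\begin{example}\label{ex}
(a) If $\operatorname{var}(\mu)=1$, then $\rho$ is a probability measure, and Jensen's inequality gives
\[
\int\log F'(x)\,dx\ge\iint\log\Big(1+\frac1{(t-x)^2}\Big)dx\,d\rho(t)=2\pi .
\]
Thus $\kappa\ge2\pi$. Equality holds for Boole's transformation $x\mapsto x-1/x$. Its natural extension is therefore a factor of $\bY_\mu$, up to scale, for every $\mu$ in Theorem \ref{thm:class}.

(b) Let $Tx=x+k^{-1}\sum_{j=1}^k(jb-x)^{-1}$, where $b>0$ and $k\ge2$. Factoring $T'$ shows that $\kappa=2\pi\sum_j\Im c_j$, where the $c_j$ are the $k$ critical points in $\CP$. This is continuous in $b$. It tends to $2\pi$ as $b\to0$ and to $2\pi\sqrt k$ as $b\to\infty$. So every value in $[2\pi,\infty)$ occurs, and maps of different degrees can have isomorphic natural extensions.

(c) Let
\[
Tx=x+\sum_{k=1}^\infty\frac{1}{k^2(k-x)}.
\]
Then $F'(x)\ge5$ for $|x-k|\le1/(2k)$, so $\kappa=\infty$. Up to scale, the natural extension of this map is isomorphic to the classical random walk $\bS$.
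\end{example}

\section{The Proofs}

In Sections 4.1--4.3 the measure $\mu$ is recurrent. After a dilation, we may assume that $y=1$ in \eqref{eq:an}.

\subsection{A Brownian extension}

Put $g(z)=F(z+i)-i$. This map is analytic on the closed upper half-plane, with $\Im g>0$ there. Define
\[
q(u,v)=P_{g(u)}(v)>0,\qquad u,v\in\RR.
\]

\begin{lem}\label{lem:q}
For all $z\in\CP$ and $v\in\RR$,
\[
\int P_z(u)q(u,v)\,du=P_{g(z)}(v),\qquad\int q(u,v)\,du=1.
\]
Moreover, there is $\eps_0\in(0,1)$ such that $q(u,v)\ge\eps_0\,q(u,0)P_i(v)$ for all $u,v$.
\end{lem}

\begin{proof}
The function $z\mapsto P_{g(z)}(v)$ is positive, harmonic and continuous up to $\RR$, and it tends to zero along the imaginary axis. Hence it is the Poisson integral of its boundary values. For the second identity, take $z=it$, multiply by $\pi t$ and let $t\to\infty$.

Since $q(u,v)/q(u,0)\ge(1+|v|/|g(u)|)^{-2}$, it remains to show that $\inf_u|g(u)|>0$. Write $\varphi(z)=F(z)-z$, so that $g(u)=u+\varphi(u+i)$. The Cauchy--Schwarz inequality in the Nevanlinna form gives
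\[
|\varphi(u+i)-\varphi(i)|^2\le u^2\,\Im\varphi(u+i)\,\Im\varphi(i).
\]
If $g(u_k)\to0$, then $|u_k|\to\infty$ and $\Im\varphi(u_k+i)\to0$. Hence $\varphi(u_k+i)=o(|u_k|)$, which contradicts $g(u_k)\to0$.
\end{proof}

Consider the following Markov chain of paths. Given that $\gamma_{n-1}$ ends at $u_{n-1}+i$, let $\gamma_n$ be a planar Brownian motion started at $F(u_{n-1}+i)$ and stopped on the line $\RR+i$, at the point $u_n+i$. Then $(u_n)$ is a Markov chain with transition density $q$. By Lemma \ref{lem:q}, there is a stationary $\sigma$-finite measure $m$ on sequences $(\gamma_n)_{n\in\mathbb Z}$ under which each $u_n$ has Lebesgue law.

\begin{lem}\label{lem:lift}
There is a factor map $(\gamma_n)\mapsto(x_n)$ onto $\bY_\mu$ with the following properties.
\begin{enumerate}
\item Each $x_n$ is a function of $(u_n,\gamma_{n+1},\gamma_{n+2},\dots)$.
\item For $n\le0$, the law of $x_n$ given $(\gamma_k)_{k\le0}$ is $P_{\zeta_n}$ for some $\zeta_n\in\CP\cup\RR$. Here $\zeta_0=u_0+i$, and $F(\zeta_n)=\zeta_{n+1}$ whenever $n<0$ and $\zeta_n\in\CP$.
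\item The variable $x_0$ is not a function of $(u_n)_{n\in\mathbb Z}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $u$ such that $u+i$ is not a critical point of any iterate of $F$. This excludes only countably many $u$. Let $\beta=\beta^0$ be a Brownian motion from $u+i$, stopped when it reaches $\RR$, at time $\tau_\infty$ and at the point $x_0$. After its natural time change, $F\circ\beta^0$ is a stopped Brownian motion from $F(u+i)$, and it ends at $F(x_0)$. Continue it by an independent Brownian motion until it reaches $\RR$. If $F(x_0)$ is real, nothing is added. Cut the resulting path at its first visit to $\RR+i$ into two pieces, $\gamma_1$ and $\beta^1$.

Given $\gamma_1$, the path $\beta^1$ is a Brownian motion from $u_1+i$ stopped on $\RR$. So we can repeat the operation, and we obtain paths $\gamma_n,\beta^n$ and endpoints $x_n$ of $\beta^n$. By construction, $(\gamma_n)_{n\ge1}$ is our chain of paths started from $u_0=u$. Also, $(x_n)_{n\ge0}$ is a Markov chain with kernel $P_{F(x)}$ and initial law $P_{u+i}$.

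Let $\tau_n$ be the first time $t<\tau_\infty$ at which $\Im F^{\circ n}(\beta_t)=1$, and let $\tau_n=\tau_\infty$ if there is none. By \eqref{eq:gain} and \eqref{eq:up}, $0=\tau_0\le\tau_1\le\cdots$ and $\tau_n\uparrow\tau_\infty$. If $\tau_{n-1}<\tau_\infty$, then the time-changed image of $\beta|_{[\tau_{n-1},\tau_n)}$ under $F^{\circ n}$ is an initial segment of $\gamma_n$. It exhausts $\gamma_n$ if $\tau_n<\tau_\infty$. Almost surely $\beta$ avoids the countably many critical points of the iterates. Hence this portion of $\beta$ is the unique maximal lift of $\gamma_n$ under $F^{\circ n}$ that starts at $\beta_{\tau_{n-1}}$.

It follows that $\beta|_{[0,\tau_n]}$ is a measurable function of $(u,\gamma_1,\dots,\gamma_n)$, and therefore
\[
\beta^0=\Phi(u,\gamma_1,\gamma_2,\dots)
\]
for a measurable map $\Phi$. Since $u_n$ has a density, also $\beta^n=\Phi(u_n,\gamma_{n+1},\dots)$ almost surely. We use this formula to define $\beta^n$ and $x_n$ for all $n\in\mathbb Z$ in the stationary setting. As $\int P_{u+i}\,du$ is Lebesgue measure, we obtain a factor map onto $\bY_\mu$ which satisfies (1).

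On $\{\tau_k<\tau_\infty\}$ the paths $\gamma_1,\dots,\gamma_k$ are determined by $\beta|_{[0,\tau_k]}$. On the complement, $x_0=\beta_{\tau_k}$ is determined by these paths. The strong Markov property thus gives
\begin{equation}\label{eq:condlaw}
\operatorname{Law}(x_0\mid\gamma_1,\dots,\gamma_k)=P_{\beta_{\tau_k}}.
\end{equation}
On the first event, $F(\beta_{\tau_k})$ is the position of $\beta^1$ at its own time $\tau_{k-1}$. So (2) holds, with $\zeta_n$ the position of $\beta^n$ at its own time $\tau_{|n|}$.

Suppose that (3) fails. By the Markov property there is a starting point $u$ for which $x_0$ is a function of $(u_n)_{n\ge1}$. Then the conditional law in \eqref{eq:condlaw}, and hence $\beta_{\tau_k}$, depends only on $u_1,\dots,u_k$. So for each $k$, conditionally on $\beta|_{[0,\tau_{k-1}]}$ and on $\tau_{k-1}<\tau_\infty$,
\begin{equation}\label{eq:function}
\beta_{\tau_k}\text{ is almost surely a function of }u_k.
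\end{equation}

Assume first that $\tau_k=\tau_\infty$ with positive probability for some $k$, and take the least such $k$. On this event $\Im F^{\circ k}(x_0)>1$ almost surely, because $1$ is admissible. Given $\beta$, the path $\gamma_k$ continues from $F^{\circ k}(x_0)$ as a Brownian motion, so $u_k$ has a Cauchy law. Thus on this event $(x_0,u_k)$ has a planar density, conditionally on $\beta|_{[0,\tau_{k-1}]}$. This contradicts \eqref{eq:function}.

Otherwise all $\tau_k<\tau_\infty$ almost surely. Then $F$ is inner, since \eqref{eq:up} shows that $\tau_k=\tau_\infty$ for large $k$ whenever $F(x_0)\in\CP$. Let $D_k$ be the component of $\{\Im F^{\circ k}>1\}$ that contains $u+i$. Then $\tau_k$ is the exit time from $D_k$, and $D_k\uparrow\CP$. By \eqref{eq:function} there is a bounded Borel function $\psi$ such that
\[
1/(b+i)=\psi(F^{\circ k}(b)-i)
\]
for almost every $b\in\partial D_k$, with respect to harmonic measure at some point of $D_k$. The harmonic measures of $D_k$ are all equivalent. Integrating, and using conformal invariance, we get
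\[
\frac1{w+i}=\int\psi\,dP_{F^{\circ k}(w)-i},\qquad w\in D_k.
\]
So $F^{\circ k}$, and hence $F$, is injective on $D_k$ for every $k$. A univalent inner function is a M\"obius map. Therefore $\mu$ is degenerate, a contradiction.
\end{proof}

\subsection{Two kinds of marks}

Fix $0<\eps<\eps_0$. Given the sequence $\gamma=(\gamma_n)$, choose independent variables $r_n,o_n\in\{0,1\}$ with
\[
m(r_n=1\mid\gamma)=\frac{\eps\,q(u_{n-1},0)P_i(u_n)}{q(u_{n-1},u_n)},\qquad m(o_n=1\mid\gamma)=\eps P_i(x_n).
\]
The $r_n$ will mark regenerations, and the $o_n$ form a noisy observation of the walk. Let $\bX$ be the shift of $(\gamma_n,r_n,o_n)$. Let $\cY,\cW,\cR,\cO$ be the factors generated by $(x_n)$, $(u_n)$, $(r_n)$ and $(o_n)$, respectively.

\begin{lem}\label{lem:R}
The shift $\bX$ is a system. It is Bernoulli over $\cW$ and over $\cR$, and $\cR$ defines the renewal shift $\bR_\eps(a)$. Moreover, $\cY\vee\cO$ is Bernoulli over $\cY$.
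\end{lem}

\begin{proof}
Given $(u_k,r_k)_{k<n}$, the probability that $r_n=1$ and $u_n\in dv$ is $\eps q(u_{n-1},0)P_i(v)\,dv$. Hence $m(r_0=1)=\eps$. At a time when $r_n=1$, the variable $u_n$ has law $P_i$ and is independent of the past. So these times cut $(u_n,r_n)$ into i.i.d.\ blocks. By Lemma \ref{lem:q},
\[
m(r_n=1\mid r_0=1)=\eps P_{g^{\circ n}(i)}(0)=\eps a_n .
\]
Since $\Im F^{\circ n}(2i)\ge2$, we have $2\pi a_n\ge\Im(-1/F^{\circ n}(2i))$. Thus $\sum a_n=\infty$, and the renewal process is recurrent.

The measure $P_i$ is equivalent to Lebesgue measure, so almost every orbit visits the set $\{r_0=1\}$, which has finite measure, infinitely often. It follows that the shift of $(u_n,r_n)$ is conservative, and that it is the tower over the i.i.d.\ sequence of blocks. It is therefore ergodic and Bernoulli over $\cR$. The renewal process is null recurrent because $m$ is infinite.

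The remaining assertions follow from conditional independence. The $\gamma_n$ are independent given $(u_n)$, and also given $(u_n,r_n)$. The $r_n$ and $o_n$ are independent given $\gamma$, and the $o_n$ are independent given $\cY$.
\end{proof}

The next lemma is the main step.

\begin{lem}\label{lem:O}
The system $\bX$ is Bernoulli over $\cO$.
\end{lem}

\begin{proof}
For $\zeta\in\CP\cup\RR$ we have
\[
\int\Big|\frac1{x+i}-\frac1{\zeta+i}\Big|^2dP_\zeta(x)=\frac{\Im\zeta+1}{|\zeta+i|^2}-\frac1{|\zeta+i|^2}=\frac{\Im\zeta}{|\zeta+i|^2}.
\]
By Lemma \ref{lem:lift} (2) and \eqref{eq:gain}, these variances telescope:
\begin{equation}\label{eq:tele}
\mathbb E\Big[\sum_{n<0}\Big|\frac1{x_n+i}-\frac1{\zeta_n+i}\Big|^2\,\Big|\,(\gamma_k)_{k\le0}\Big]\le\frac1c\sum_{n<0,\ \zeta_n\in\CP}(\Im\zeta_{n+1}-\Im\zeta_n)\le\frac1c .
\end{equation}

Put $\xi_n=(\gamma_n,r_n)$, and consider the past $\xi^-=(\xi_n)_{n\le0}$ and the future $\xi^+=(u_1,(\xi_n)_{n\ge2})$. Write $o^-=(o_n)_{n\le0}$ and $o^+=(o_n)_{n\ge1}$. By Lemma \ref{lem:lift} (1), the law of $(\xi^+,o^+)$ given $\xi^-$ is obtained by applying a fixed kernel to $q(u_0,u_1)\,du_1$. Since $q>0$, its measure class does not depend on $\xi^-$.

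Given all the $\xi_n$ and $o^+$, the law of $o^-$ is a product measure with success probabilities $\eps/(\pi|x_n+i|^2)\in(0,1/2)$. By \eqref{eq:tele}, almost surely
\[
\sum_{n\le0}\Big(\frac1{|x_n+i|}-\frac1{|\zeta_n+i|}\Big)^2<\infty.
\]
Kakutani's theorem \cite{Kak} shows that this product measure is equivalent to the one with success probabilities $\eps/(\pi|\zeta_n+i|^2)$. The latter depends only on $\xi^-$. Hence the joint law of $(\xi^-,o^-)$ and $(\xi^+,o^+)$ is equivalent to a product measure. By Fubini's theorem,
\begin{equation}\label{eq:equiv}
\begin{gathered}
\text{given $\cO$, the joint law of $\xi^-$ and $\xi^+$ is almost surely}\\
\text{equivalent to the product of its marginals.}
\end{gathered}
\end{equation}

Now induce on $\{o_0=1\}$, with normalized measure $\mathbb P$ and visiting times $t_j$, where $t_0=0$. Let $Q_j$ be the cell of the block $(\xi_n)_{t_j\le n<t_{j+1}}$ in some finite partition of the space of blocks. Set
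\[
\mathcal P=\cO\vee\sigma(Q_j:j<0),\qquad\mathcal F_k=\cO\vee\sigma(Q_j:j\ge k).
\]
Let $\mathbb P'$ be the measure on $\mathcal P\vee\mathcal F_2$ that agrees with $\mathbb P$ on both $\sigma$-algebras and makes them conditionally independent given $\cO$. By \eqref{eq:equiv}, $\mathbb P$ and $\mathbb P'$ are equivalent. So a set that belongs to both $\mathcal P$ and $\mathcal F_2$, modulo null sets, is conditionally independent of itself and lies in $\cO$. By (\textbf{P5}), $\bigcap_k\mathcal F_k=\cO$.

If $f$ is $\mathcal P$-measurable, $f'$ is $\mathcal F_2$-measurable and both are bounded, then in $L^1$
\[
\mathbb E'[ff'\mid\mathcal P\vee\mathcal F_k]=f\,\mathbb E[f'\mid\mathcal F_k]\ \longrightarrow\ f\,\mathbb E[f'\mid\cO]=\mathbb E'[ff'\mid\mathcal P].
\]
Sums of such products are dense in $L^1(\mathbb P')$. Therefore the density $D=d\mathbb P/d\mathbb P'$ satisfies
\[
\mathbb E'[D\mid\mathcal P\vee\mathcal F_k]\longrightarrow\mathbb E'[D\mid\mathcal P]=1\quad\text{in }L^1(\mathbb P').
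\]
This is the total variation condition in (\textbf{P4}). So $(Q_j)$ generates a Bernoulli extension of $\cO$. Refining the partition and applying (\textbf{P4}) again proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:markov}}

We first find a factor of $\cY$ over which there is enough entropy to accommodate both kinds of marks. By Lemma \ref{lem:R}, $\cY\vee\cW$ is Bernoulli over $\cW$, and by Lemma \ref{lem:lift} (3) it is larger than $\cW$. So (\textbf{P3}) gives a number $\delta>0$ with
\[
h(\cY|\cW)>4\delta .
\]
Note that $\int\eta(b/(1+x^2))\,dx\to0$ as $b\downarrow0$.

Let $\cC$ be the factor generated by the event $\{0\le x_0\le b\}$, where $b\le1$. Given $u_0$, this event has probability at most a constant times $b/(1+u_0^2)$. By (\textbf{P2}), we can choose $b$ so that $h(\cC|\cW)<\delta$. By (\textbf{P6}), there is a factor $\cY_0$ with $\cC\subset\cY_0\subset\cY$ such that $h(\cY_0|\cC)<\delta$ and $\cY$ is Bernoulli over $\cY_0$. Then (\textbf{P1}) gives
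\[
h(\cY_0|\cW)<2\delta .
\]
None of these choices involves $\eps$.

The definitions of the marks give
\[
m(r_0=1|u_0)=\eps P_i(u_0),\qquad m(r_0=1|x_0)=\eps P_{2i}(x_0),
\]
\[
m(o_0=1|u_0)=\eps P_{2i}(u_0),\qquad m(o_0=1|x_0)=\eps P_i(x_0).
\]
Put $\cN=\cR\vee\cO$. By (\textbf{P1}) and (\textbf{P2}), for all small $\eps$ we have $h(\cN|\cW)<\delta$ and $h(\cN|\cY)<\delta$. Consequently,
\[
h(\cY|\cY_0\vee\cN)\ge h(\cY|\cY_0\vee\cN\vee\cW)\ge h(\cY|\cW)-h(\cY_0\vee\cN|\cW)>\delta .
\]
Expanding $h(\cY\vee\cN|\cY_0)$ in two ways, we obtain
\[
h(\cN|\cY_0)+\delta\le h(\cY\vee\cN|\cY_0)\le h(\cY|\cY_0)+\delta.
\]
Thus, whether or not these entropies are finite, there is $e\in[0,\infty]$ such that
\begin{equation}\label{eq:room}
h(\cY|\cY_0)=h(\cN|\cY_0)+e .
\end{equation}

We now make the exchange. Put $b_1=h(\cO|\cY_0)$ and $b_2=h(\cR|\cY_0\vee\cO)$, so that $b_1+b_2=h(\cN|\cY_0)$. The factor $\cY\vee\cO$ is Bernoulli over $\cY$, hence over $\cY_0$. Passing to an intermediate factor, we get
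\[
\bY_0\vee\bO\cong\bY_0[b_1].
\]
By Lemma \ref{lem:O}, both $\cY_0\vee\cO$ and $\cY_0\vee\cN$ are Bernoulli over $\cO$. With $b_0=h(\cY_0|\cO)$, this yields
\[
\bY_0\vee\mathbf N\cong\bO[b_0+b_2]\cong(\bY_0\vee\bO)[b_2]\cong\bY_0[b_1+b_2].
\]
By Lemma \ref{lem:R}, we also have $\bY_0\vee\mathbf N\cong\bR_\eps(a)[d]$ for some $d\in[0,\infty]$. Finally, by \eqref{eq:room},
\[
\bY_\mu\cong\bY_0[b_1+b_2+e]\cong(\bY_0\vee\mathbf N)[e]\cong\bR_\eps(a)[d+e].
\]
This proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:clt}}

Write $\Delta c_n=c_{n+1}-c_n$. Let $\mathcal K$ be the class of convergent complex sequences with $\sum_nn|\Delta^2c_n|<\infty$. The argument for the next lemma follows \cite{AK,ALP}.

\begin{lem}\label{lem:kaluza}
Let $\bR_\eps(a)$ and $\bR_{\eps'}(a')$ be renewal shifts as in Section 2.3. If $\log(a_n/a_n')$ belongs to $\mathcal K$ and tends to zero, then $\bR_\eps(a)[\infty]\cong\bR_{\eps'}(a')[\infty]$.
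\end{lem}

\begin{proof}
Let $v$ and $v'$ be the two renewal sequences, and put $d_n=\log(v_n/v_n')$. Then $d_0=0$ and $d_n\to d_\infty=\log(\eps/\eps')$. The sequences
\[
e_n^\pm=\sum_{k\ge n}(k-n+1)(\Delta^2d_k)^\pm
\]
are convex and decrease to zero, and $d_n-d_\infty=e_n^+-e_n^-$. Hence $w_n^\pm=\exp(e_n^\pm-e_0^\pm)$ is bounded and log-convex, with $w_0^\pm=1$ and a positive limit $w_\infty^\pm$. Moreover,
\[
v_nw_n^-=v_n'w_n^+,\qquad\eps w_\infty^-=\eps'w_\infty^+ .
\]
By Kaluza's theorem \cite{Kal}, $w^\pm$ is a renewal sequence. It is aperiodic and positive recurrent. Its stationary renewal process is therefore weak Bernoulli, and defines a Bernoulli shift $\mathbf B^\pm$ \cite{Orn}.

The product $\bR_\eps(a)\times\mathbf B^-$ is Bernoulli over its first coordinate. It splits into independent blocks at the simultaneous renewals, so it is also Bernoulli over the renewal shift $\bR^*$ that they generate. This shift has renewal sequence $vw^-$, and its renewal set has measure $\eps w_\infty^-$. Thus $\bR_\eps(a)[\infty]\cong\bR^*[\infty]$. The product $\bR_{\eps'}(a')\times\mathbf B^+$ leads to the same $\bR^*$.
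\end{proof}

\begin{lem}\label{lem:orbit}
If $\mu$ has mean zero and variance one, then $\log(\pi\sqrt{2n}\,a_n)$ belongs to $\mathcal K$ and tends to zero.
\end{lem}

\begin{proof}
We need two elementary properties of $\mathcal K$. First, for $(c_n)\in\mathcal K$ the identity $\Delta c_n=-\sum_{k\ge n}\Delta^2c_k$ shows that $n\Delta c_n$ is bounded and $\sum|\Delta c_n|<\infty$. By Taylor's formula, a function of finitely many sequences in $\mathcal K$ which is $C^2$ near their limits gives a sequence in $\mathcal K$. Second, if $\sum|\Delta b_n|<\infty$, then the means
\[
\bar b_n=\frac1n\sum_{k=0}^{n-1}b_k=b_0+\sum_{j\ge1}(b_j-b_{j-1})\Big(1-\frac jn\Big)^+
\]
belong to $\mathcal K$, because $\sum_nn|\Delta^2(1-j/n)^+|\le3$ for every $j$.

Now $\varphi(z)=F(z)-z=\int(t-z)^{-1}d\rho(t)$, where $\rho$ is a probability measure. We have $F(z)^2=z^2-2B(z)$ with $B(z)=-z\varphi(z)-\varphi(z)^2/2$. In each cone $|\Re z|\le K\Im z$, we have $B(z)\to1$ as $z\to\infty$, and
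\begin{equation}\label{eq:Bprime}
|B'(z)|\le C_K\Big(\int\frac{|t|\,d\rho(t)}{t^2+|z|^2}+\frac1{|z|^3}\Big).
\end{equation}
Choose $L$ so large that $|B(z)-1|\le1/2$ when $|\Re z|\le\Im z$ and $|z|\ge L$. By induction, $|F^{\circ n}(iL)^2+L^2+2n|\le n$, and the orbit of $iL$ stays in this region and tends to infinity.

By the Schwarz--Pick lemma, the orbit $z_n=F^{\circ n}(2iy)$ remains at bounded hyperbolic distance from that of $iL$. So it too tends to infinity in a cone. Hence $b_n=B(z_n)\to1$ and
\[
z_n^2=-4y^2-2n\bar b_n,\qquad z_n\sim i\sqrt{2n},\qquad|z_{n+1}-z_n|=O(n^{-1/2}).
\]
For every real $t$,
\[
\sum_{n\ge1}\frac{|t|}{\sqrt n\,(t^2+n)}\le\int_0^\infty\frac{|t|\,ds}{\sqrt s\,(t^2+s)}\le\pi .
\]
Together with \eqref{eq:Bprime}, this gives $\sum|\Delta b_n|<\infty$. Thus $(\bar b_n)\in\mathcal K$. For large $n$,
\[
\pi\sqrt{2n}\,a_n=\Im\frac{i}{\sqrt{\bar b_n+2y^2/n}-y/\sqrt{2n}},
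\]
with the principal square root. This sequence tends to $1$. Since $n^{-1/2}$ belongs to $\mathcal K$, the lemma follows.
\end{proof}

We also record an entropy estimate. Suppose that a set $E$ of finite measure has return time $R$, and that a factor $\cA$ is generated by a partition of $E$ into at most three sets. The induced system is generated by this partition and $R$. Comparing the law of $R$ with the probabilities $6/(\pi k)^2$ gives
\begin{equation}\label{eq:small}
h(\bA)\le2m(E)+2\int_E\log R\,dm .
\end{equation}
For a renewal sequence $v$ with gap $R$, we have $\sum_{k=0}^nv_k\,\mathbb P(R>n-k)=1$, and therefore $\mathbb P(R>n)\le1/(v_0+\dots+v_n)$. So if $a_1+\dots+a_n\ge c_1\sqrt n$ for all $n$, with $c_1>0$, then the renewal set $E$ of $\bR_\eps(a)$ satisfies
\begin{equation}\label{eq:log}
\int_E\log R\,dm\le\sum_{n\ge1}\frac{\eps}{n(1+c_1\eps\sqrt n)} .
\end{equation}
The right side is finite and tends to zero with $\eps$.

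\begin{proof}[Proof that (1) implies (2)]
We may assume that the variance is one. By Lemma \ref{lem:orbit}, $\mu$ is recurrent. So $\bY_\mu\times\bU\cong\bR_\eps(a)[\infty]$ by Theorem \ref{thm:markov}.

The returns of $\bS$ to the origin have renewal sequence $v_n'=\binom{2n}n4^{-n}$, and they generate $\bR_{\eps'}(a')$ with $\eps'=\sqrt{2\pi}$ and $a_n'=v'_n/\eps'$. The excursions are independent, so $\bS$ is Bernoulli over this factor. The factor has finite entropy by \eqref{eq:small} and \eqref{eq:log}. The entropy of $\bS$ is the sum over all sites of the mass times the step entropy \cite{Krengel}, which is infinite. Hence $\bS\cong\bR_{\eps'}(a')[\infty]$.

Finally, $\log(\pi\sqrt{2n}\,a_n')=\log(\sqrt{\pi n}\,v_n')$ tends to zero. Its second differences are $O(n^{-3})$, because $v'_{n+1}/v'_n=(2n+1)/(2n+2)$. Lemmas \ref{lem:orbit} and \ref{lem:kaluza} now give $\bY_\mu\times\bU\cong\bS$.
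\end{proof}

Clearly (2) implies (3).

\begin{proof}[Proof that (3) implies (1)]
A factor of $\bS$ is conservative, so $\mu$ is recurrent. By Theorem \ref{thm:markov} and Section 2.3, the sums $A_n=a_1+\dots+a_n$ are asymptotic to a positive multiple of $\sqrt n$. Put $z_n=F^{\circ n}(2iy)$ and $y_n=\Im z_n$. By \eqref{eq:up}, $y_n\to\infty$ and $\pi a_n\sim y_n/|z_n|^2$.

Suppose that $\rho$ is infinite. By Fatou's lemma, $|z|^2\int|t-z|^{-2}d\rho(t)\to\infty$ as $z\to\infty$. So \eqref{eq:gain} gives $a_n=o(y_{n+1}-y_n)$, and hence $A_{n-1}=o(y_n)$. As $a_n=O(1/y_n)$, we obtain $A_n^2-A_{n-1}^2\to0$. Thus $A_n=o(\sqrt n)$, a contradiction.

The variance is therefore finite, and $|z_{n+1}-z_n+m(\mu)|\le\rho(\RR)/y_n$. In particular, $y_n=O(\sqrt n)$. If $m(\mu)\ne0$, then $|z_n|\sim|m(\mu)|n$ and $a_n=O(n^{-3/2})$. This contradicts $A_n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

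Dilations do not change $\kappa$, so we assume that both variances are one. Let $J$ be the integral in \eqref{eq:entropy}. For an arbitrary random variable, $H(\,\cdot\,|\,\cdot\,)$ denotes the expectation of minus the logarithm of the conditional mass of the observed value. It equals the supremum of the conditional entropies of its finite partitions.

We first show that $h(\bY_\mu)\ge J$. Induce on $\{x_0\in C\}$, where $C$ is a bounded interval. The positions at the visits to $C$ form a stationary Markov chain, whose entropy is at least $H(x_0|x_R)$, where $R$ is the return time.

Suppose that $\mu$ is not singular, and let $C$ meet the set $\{\Im F>0\}$ in positive measure. On that set $F'=\infty$, so $J=\infty$. Also, every $\delta_x\triangleright\mu$ has a positive density there. Hence $H(x_0|x_R)=\infty$, and \eqref{eq:entropy} holds.

Now let $\mu$ be singular. The mass of $\delta_{Tx}\triangleright\mu$ at $x$ is
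\[
\lim_{t\downarrow0}\frac{it}{F(x+it)-Tx}=\frac1{F'(x)} .
\]
So the conditional mass of $x_0$ given $x_R$ is $\prod_{j=0}^{R-1}1/F'(x_j)$. Kac's formula gives $h(\bY_\mu)\ge J$. The same computation shows that $J$ is the integral of the conditional entropy of $x_{-1}$ given $x_0$.

For the reverse inequality, take $y=1$ and induce $\bX$ on $\{r_0=1\}$, with visiting times $t_k$, where $t_0=0$. Let $Q_k$ be the cell of $x_{t_k}$ in a finite partition of $\RR$. Put $Q^{(n)}=(Q_{-n},\dots,Q_{-1})$ and $\mathcal G=\cR\vee\sigma(\gamma_j:j<0)$. By stationarity and martingale convergence, $H(Q_{-k}|\mathcal G)\to0$ as $k\to\infty$. Hence $H(Q^{(n)}|\mathcal G)=o(n)$.

Because of the regeneration at time $0$, $x_0$ is independent of $\mathcal G$ given $\cR$. The conditional mutual information of $Q^{(n)}$ and $x_0$ given $\cR$ is thus at most $H(Q^{(n)}|\mathcal G)$. Since $x_{j+1}=Tx_j$, the chain rule gives
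\[
H(Q^{(n)}|\cR)\le H(Q^{(n)}|\cR,x_0)+o(n)\le nH(x_{t_{-1}}|\cR,x_0)+o(n).
\]
By the chain rule and Kac's formula, $\eps H(x_{t_{-1}}|\cR,x_0)$ is the $m$-integral of the conditional entropy of $x_{-1}$ given $x_0$ and $\cR$. This is at most $J$. As the partition is refined, the processes $(Q_k)$ generate $\cY$ over $\cR$. Therefore $h(\cY|\cR)\le J$ and
\[
h(\bY_\mu)\le h(\bR_\eps(a))+J .
\]
Letting $\eps\to0$ and using \eqref{eq:small} and \eqref{eq:log} proves \eqref{eq:entropy}. By Example \ref{ex} (a), $\kappa\ge2\pi$.

We turn to the classification. Let $a$ and $a'$ be the sequences \eqref{eq:an} for $\mu$ and $\nu$. By Lemmas \ref{lem:kaluza} and \ref{lem:orbit}, for every small $\eps$ there is a single system which is Bernoulli over a copy of $\bR_\eps(a)$ and over a copy of $\bR_\eps(a')$. Let $\bE$ be the factor generated by these two copies. It is Bernoulli over each of them.

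Apply \eqref{eq:small} to the union of the two renewal sets. On each of the two sets, the return time to the union is at most the return time to that set. So \eqref{eq:log} shows that $h(\bE)<2\pi$ when $\eps$ is small. By Theorem \ref{thm:markov}, $\bY_\mu$ is a Bernoulli extension of $\bR_\eps(a)$, and its entropy exceeds that of $\bE$. The same holds for $\bY_\nu$ and $\bR_\eps(a')$. Hence (\textbf{P3}) gives
\[
\bY_\mu\cong\bE[\kappa(\mu)-h(\bE)],\qquad\bY_\nu\cong\bE[\kappa(\nu)-h(\bE)].
\]
This proves the ``if'' parts of (1) and (2).

Conversely, both systems have return sequence asymptotic to $\sqrt{2n}/\pi$. So a factor map up to scale must preserve the measure, and it cannot increase Krengel entropy. This completes (1) and (2).

Finally, $\bS$ has infinite entropy, so it can be isomorphic to $\bY_\mu$ up to scale only if $\kappa(\mu)=\infty$. In that case $\bY_\mu\cong\bE[\infty]\cong\bY_\mu\times\bU$, and Theorem \ref{thm:clt} yields (3).\qed

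\end{document}
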